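# The genus-zero crepant resolution conjecture for projective Gorenstein orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any projective Gorenstein orbifold and $Y$ any projective crepant resolution of its coarse space. We prove that the genus-zero Gromov–Witten series of $X$ and $Y$ converge in the crepant variables, and that their big quantum $D$-modules are two charts of one algebraic family. After analytic continuation, their Givental cones are identified by a linear symplectic map. No torus action, positivity or semisimplicity is assumed.

## 1. Results

An *orbifold* is a smooth connected Deligne–Mumford stack over $\mathbb C$ with trivial generic stabilizer. The components of an inertia stack are called *sectors*. For a projective orbifold $V$, let $H_V$ be the even cohomology of the inertia stack $IV$, graded by half the Chen–Ruan degree. Put
$$L_V(\tau)\alpha=\alpha+\sum_{\beta,k,i}\frac{Q^\beta}{k!}\Big\langle\alpha,\tau,\dots,\tau,\frac{\phi_i}{z-\psi}\Big\rangle_{0,k+2,\beta}\phi^i .$$
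Up to $z\mapsto -z$, the spaces $L_V(\tau)H_V[z]$ are the tangent spaces of Givental's cone $\mathcal L_V$, and $\mathcal L_V=\bigcup_\tau zL_V(\tau)H_V[z]$.

Let $X$ be a Gorenstein orbifold with projective coarse space $S$, and let $\pi:Y\to S$ be a projective crepant resolution. Let $\mathbf 1_1,\dots,\mathbf 1_r$ be the classes of the age-one sectors of $X$, and $E_1,\dots,E_r$ the exceptional divisors. For $s\in\mathbb C^r$ and $\sigma\in\bigoplus\mathbb CE_v$, put
$$\mathbf L_X=L_X\Big(\sum s_v\mathbf 1_v+\tau\Big),\qquad \mathbf L_Y=e^{\sigma/z}L_Y(\tau)\big|_{Q^\beta\mapsto Q^{\pi_*\beta}e^{\sigma\cdot\beta}}.$$
Both are formal series in $\tau$ and in the Novikov variables $Q^d$ of $S$.

**Theorem 1.**

1. *Convergence.* All coefficients of $\mathbf L_X$ converge on one polydisc around $s=0$. All coefficients of $\mathbf L_Y$ converge for $-\operatorname{Re}\sigma$ in one translate of the relatively ample cone.
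2. *Global quantum $D$-module.* There are a Zariski open set $B\subset\mathbb C^r$ and a flat connection, with a simple pole along $z=0$, on a free module over $\mathcal O(B)[z][[Q,t]]$. Over two analytic open subsets of $B$, with coordinates $s$ and $\sigma$, it is isomorphic to the big quantum $D$-modules of $X$ and $Y$ respectively.
3. *Cones.* There is a degree-preserving $\mathbb C[z^{\pm1}]$-linear symplectic isomorphism $\mathbb U:H_X[z^{\pm1}]\to H_Y[z^{\pm1}]$ with $\mathbb U(\mathcal L_X)=\mathcal L_Y$ after analytic continuation. It commutes with multiplication by $H^2(S)$, and $\mathbb U(1)=1+O(z^{-1})$.

The equality in (3) has the following meaning. There is a family of subspaces, holomorphic on the universal cover of $B$ and formal in $(Q,t)$. It equals $\mathbf L_XH_X[z]$ on one open set and $\mathbb U^{-1}\mathbf L_YH_Y[z]$ on another, in each case after an invertible formal change of variables $t\mapsto\tau$.

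**Corollary 2.** Suppose $X$ is hard Lefschetz, that is, $\operatorname{age}(g)=\operatorname{age}(g^{-1})$ for every sector. Then there are a graded isometry $U_0:H_X\to H_Y$ and a class $c\in\bigoplus\mathbb CE_v$ such that, after analytic continuation,
$$U_0(\alpha\star_\tau\beta)=U_0\alpha\star_{U_0\tau+c}U_0\beta .$$

Theorem 1 applies to every projective Gorenstein orbifold of dimension three. Corollary 2 applies, in all curve classes, to transverse ADE singularities and to the Hilbert–Chow resolution for every smooth projective surface.

**Previous work.** The conjecture is due to Ruan, Bryan–Graber [BG] and Coates–Corti–Iritani–Tseng; see [CIT, CR]. Parts (2) and (3) are the projective, non-equivariant forms of Conjectures 2.1 and 2.2 of Brini–Cavalieri–Ross [BCR]. Convergence for $Y$ is taken as an assumption in [CR]. The best previous results that I know are the following.

- Toric orbifolds and complete intersections in them: Coates–Iritani–Jiang [CIJ].
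- Surface singularities: type $A$ [CCIT1, BCR] and type $D$ [Hu, BM], in all genera. The cohomological form for ADE singularities is treated in [ADE].
- Hilbert schemes: $\mathbb C^2$ [BG, PT], and two points on $\mathbb P^2$ [Wi]. For general projective surfaces, the conjecture is known in the curve classes contracted by $\pi$ [LQ, HC].

**What is not claimed.** I do not treat higher genus or equivariant parameters. I do not identify $\mathbb U$ with a Fourier–Mukai transform, nor show that the specialization $e^c$ consists of roots of unity. The supplementary condition $\mathbb U(\mathcal H_X^+)\oplus\mathcal H_Y^-=\mathcal H_Y$ of [CR] is obtained only in the hard Lefschetz case.

**Method.** Blow up the deepest stratum of $X$, and modify $Y$ correspondingly. This gives a pair $X',Y'$ with milder singularities. The crepant divisors lying over that stratum become twisted sectors of age less than one, and quantum cohomology is *polynomial* in such directions. We show that the theories of $X$ and $Y$ are the same spectral summand of the theories of $X'$ and $Y'$, taken at two generic points of this polynomial family. Induction then produces $B$.

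The use of deformation to the normal cone, shift operators and a Fourier transform comes from Iritani's work on blowups [I2]; see also [GYY]. For spectral summands, compare [HYZZ].

## 2. The inductive statement

### Series

All series are homogeneous. We put $\deg z=1$ and $\deg Q^d=c_1\cdot d$. The coordinate dual to a class of degree $k$ has degree $1-k$. Fix an ample class $h$ on $S$, and complete with respect to $h\cdot d$ plus the order in the bulk variables. The *origin* is where $Q$ and the bulk variables vanish, and $f|_0$ is the value there. Exponents of the variables $q,w,x$ below lie in $\frac1m\mathbb Z$ for a fixed, sufficiently divisible $m$.

A series is *regular* if it has no negative powers of $z$. It is *of finite type* if its coefficients lie in a finitely generated $\mathbb C$-algebra. A matrix is *normalized* if it and its inverse are $\mathrm{Id}+O(z^{-1})$ and coefficientwise polynomial in $z^{-1}$. A *lattice* is the span of the columns of an invertible matrix over the ring of regular series.

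A Birkhoff factorization $\Lambda=\Pi R$, with $\Pi$ normalized and $R^{\pm1}$ regular, is unique. It exists if it exists at the origin. There it solves a finite linear system, and the higher terms follow by a recursion using only ring operations. So it is defined over the same field as $\Lambda$, and is of finite type if $\Lambda$ is.

We use two selection rules for genus-zero twisted curves.

- **(R1)** The degree of a line bundle is congruent modulo $\mathbb Z$ to the sum of its ages at the markings.
- **(R2)** A map to a Deligne–Mumford stack that is constant on coarse spaces factors through some $BG$. If all but two markings are untwisted, those two lie in inverse sectors. If all but one are untwisted, line bundles pull back trivially.

### Models

From now on $S$ may be any connected proper Deligne–Mumford stack with projective coarse space and trivial generic stabilizer which is étale locally $\mathbb C^k/G$, with $G\subset SL_k$ finite. Its canonical stack $X\to S$ has charts $[\mathbb C^k/G]$. A *model* $V$ of $S$ is either $X$ or an orbifold $Y$ with a representable projective crepant birational map to $S$.

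By Ito–Reid [IR], the crepant divisors of $\mathbb C^k/G$ correspond to the conjugacy classes of age one, and they are monomial valuations. So the exceptional divisors $E_1,\dots,E_r$ of $Y$ correspond to those age-one sectors $\mathbf 1_v$ of $X$ that lie over the untwisted sector of $S$. The space $H_V=\mathbb C1\oplus H_V^{>0}$ is also graded by the sectors of $S$.

Choose $\mathbb Q$-linearly independent real weights $\operatorname{val}(s_v)$. For $X$ take them positive. For $Y$ require that $\omega=\sum\operatorname{val}(s_v)E_v$ be relatively ample, which is possible because $S$ is $\mathbb Q$-factorial. Let $\mathbb F=\mathbb F_V$ be the field of series $\sum_{\gamma\in\mathbb Q^r}c_\gamma s^\gamma$ with finitely many terms below each valuation. It is algebraically closed and has derivations $\delta_v=s_v\partial_{s_v}$.

We now regard $L_V(\tau)$ as a series over $\mathbb F$.

- For $Y$, weight a class $\beta$ by $Q^{\pi_*\beta}\prod s_v^{E_v\cdot\beta}$, and put $e_v=E_v$.
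- For $X$, evaluate at $\sum s_v\mathbf 1_v+\tau$, and put $e_v=s_v\mathbf 1_v$ and $E_v=0$.

For $D\in H^2(S)$ let $\partial_DQ^d=(D\cdot d)Q^d$. The standard equations are
$$z\partial_\alpha L_V=L_V(\alpha\star),\qquad(z\partial_D+D)L_V=L_V(D\star),\qquad(z\delta_v+E_v)L_V=L_V(e_v\star).$$
The quantum $D$-module $\mathrm{QDM}(V)$ carries the operators $\nabla_\alpha=z\partial_\alpha+\alpha\star$, $\nabla_D=z\partial_D+D\star$ and $\nabla_v=z\delta_v+e_v\star$.

**Theorem 3.** Let $K=\mathbb C(a_1,\dots,a_r)$. There exist

- a vector space $H=\mathbb C1\oplus H^{>0}$, graded by degree and by the sectors of $S$;
- operators $D$, for $D\in H^2(S)$, and a connection along $K$, on $\mathcal H=H\otimes K[z^{\pm1}]$;
- a normalized matrix $\Pi(Q,t)$ over $K$, with $t\in H$, of finite type, satisfying $\Pi|_0=\mathrm{Id}$ and $\Pi1=1+t/z+O(z^{-2})$;

with the following property. For every model $V$ there are an embedding $K\subset\mathbb F_V$ with $\det(\delta_va_i)\neq0$, a graded isomorphism $g:\mathcal H\otimes_K\mathbb F_V\to H_V\otimes\mathbb F_V[z^{\pm1}]$, and an invertible change of variables $\tau=\mu(Q,t)$ with $\mu|_0=0$, such that
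$$g\,\Pi(t)=L_V(\mu(t))\,R,\qquad R^{\pm1}\text{ regular}.\tag{2.1}$$
The map $g$ respects the sectors of $S$, the subspaces $H^{>0}$ and the operators $D$. It carries the connection to $\delta_v+E_v/z$.

If $S$ is smooth, take $\Pi=L_S$. Sections 3–6 give the inductive step.

## 3. The degeneration

Let $Z\subset X$ be a connected component of the locus where the local group $G$ has maximal order, assumed greater than one. It is closed and smooth, of codimension $n\ge2$. Near a point of $Z$, the stack $S$ is étale locally $Z^\circ\times N/G$, with $Z^\circ$ smooth and $N^G=0$. Call an index $v$ *new* if its sector lies over $Z$, and *old* otherwise.

**Lemma 4.** For each model $V$ there is an orbifold $W\to S\times\mathbb A^1$, with coarse space projective over $\mathbb A^1$ and with an action of $T=\mathbb C^*$ covering the standard action on $\mathbb A^1$, such that:

1. Over $\mathbb C^*$, $W=V\times\mathbb C^*$. The central fibre is a sum of divisors $A+P$, and $A$ is a model of a stack $S'$ independent of $V$. For $V=X$, we have $A=X'=\mathrm{Bl}_ZX$.
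2. $A$ is fixed. Its normal bundle is $\mathcal O(-E)$ with weight one, where $E$ is the exceptional Cartier divisor of $S'$. On every other fixed component $T$ acts trivially, with integer normal weights of sum $1-n$.
3. $W$ is crepant over a stack $\mathcal W$. The divisor $A$ is pulled back from $\mathcal W$, where $A+Ch$ is ample for some $C>0$. Also $c_1(W)=c_1(S)+nA$.
4. The $E_v$, or the $\mathbf 1_v$, extend to $W$. The old ones restrict to those of $A$, and the new ones are disjoint from $A$. For $V=Y$, the class $\omega$ is ample over $\mathcal W$.

*Proof.* Locally $V=Z^\circ\times V_N$, where scaling lifts from $N/G$ to $V_N$. This is clear for $X$. For $Y$, choose an integral relatively ample divisor $-\sum c_vE_v$. Then
$$Y=\operatorname{Proj}\bigoplus_k\{f:\operatorname{ord}_{E_v}f\ge kc_v\text{ for all }v\}.\tag{3.1}$$
The valuations are monomial, so they are pulled back from $N/G$ and are invariant under scaling.

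For $V=X$ take $W=\mathrm{Bl}_{Z\times0}(X\times\mathbb A^1)$. Write $\bar y\in N/G$ for the image of $y\in V_N$. Locally $W$ is
$$Z^\circ\times\big[\{(y,\xi,\eta)\in V_N\times\mathbb C^2:(\bar y,\xi)\ne0\}/\mathbb C^*\big],\tag{3.2}$$
with weights $(1,1,-1)$, mapping to $(\eta\bar y,\eta\xi)$. Replacing $V_N$ by $N/G$ defines $\mathcal W$. Globally, $\mathcal W$ is the stack Proj of the push-forward of the Rees algebra to $S\times\mathbb A^1$.

For $V=Y$, define $W\to\mathcal W$ by (3.1), using the valuations $E_v\times\mathbb C^*$. Valuation ideals commute with the smooth local map $\mathcal W\to[(N/G)/\mathbb C^*]$, so $W$ is again given by (3.2).

Put $A=\{\xi=0\}$ and $P=\{\eta=0\}$ in $W$, and put $S'=\{\xi=0\}$ and $E=\{\xi=\eta=0\}$ in $\mathcal W$. The torus scales $\xi$. In the chart $\xi=1$ it acts by inverse scaling on $V_N$ and with weight one on $\eta$. The volume form of $V_N$ has scaling weight $n$, so the weights sum to $1-n$. The remaining assertions are read from (3.2) and the blowup description. ∎

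The local groups of $S'$ along $E$ are stabilizers of nonzero vectors of $N$, hence proper subgroups of $G$. So iterating $S\mapsto S'$ ends with a smooth stack.

Put $\rho=-E$. We weight a curve class of $S'$ by $Q^dq^e$, where $e=\rho\cdot\beta$. Then $\deg q=n-1>0$ and $e\ge-C\,h\cdot d$.

At $Q=0$, call a matrix $\sum_{e\ge0}q^em_e$ *admissible* if:

- each $m_e$ preserves the underlying sector of $S$ and raises the age of $\mathcal O(E)$ by $e$ modulo $\mathbb Z$;
- $m_0$ preserves $H^{>0}$, and $m_e$ has image in $H^{>0}$ for $e>0$.

A vector is treated as a map from $\mathbb C1$. Admissibility is preserved by products, inverses and Birkhoff factorization. If $\tau=O(q^{>0})$ is admissible, so is $L_A(\tau)|_{Q=0}$. This follows from (R1), (R2), and the fact that a curve with $d=0$ through a general point is constant.

## 4. The equivariant theory of $W$

Let $H_W$ be the even $T$-equivariant cohomology of $IW$. The action has limits at $0$ and proper fixed locus, so $H_W$ is free over $\mathbb C[\lambda]$. Weight curve classes by $Q^dw^{A\cdot\beta}\prod s_v^{E_v\cdot\beta}$, so that $\deg w=n$. For $V=X$, centre the bulk variable at $\sum s_v\mathbf 1_v$.

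The evaluation maps are proper. Hence the coefficients of $L_W$, which are rational in $(\lambda,z)$ by localization, are polynomial in $\lambda$ when expanded in $z^{-1}$.

Restriction to $V\times\mathbb C^*$ defines $\operatorname{res}:H_W\to H_V$, with $\lambda\mapsto0$. It is onto: the closure of the graph of $IV\times\mathbb C^*\to IV$ gives a right inverse. Its kernel consists of the classes supported on the central fibre.

Let the bulk variable $\theta$ range over a finite-dimensional graded subspace $\Theta\subset H_W$ containing a $\mathbb C[\lambda]$-basis and the push-forwards $i_*\gamma$ of all $\gamma\in H_A$. We have $\operatorname{res}L_W(\theta)=L_V(\operatorname{res}\theta)\operatorname{res}$. Put
$$M=H_W[z]\otimes\mathbb F[w^{\pm}][[Q,\theta]].$$
It carries the operators $\nabla_\alpha,\nabla_D,\nabla_v$ and $\nabla_w=zw\partial_w+(A-\lambda)\star$.

### The shift operator

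Write $[y]_k=y(y-z)\cdots(y-(k-1)z)$ and $[y]_{-k}=1/\big((y+z)\cdots(y+kz)\big)$ for $k\ge0$. On a sector of a fixed component $F$, define
$$\mathsf S=w^{1-m_F(A)}\prod_vs_v^{-m_F(E_v)}\prod_{(\nu,k,f)}[\nu+k\lambda-fz]_k\;e^{-z\partial_\lambda}.$$
Here $m_F(\cdot)$ is the weight of a line bundle along $F$. The last product runs over the Chern roots $\nu$ of the normal bundle, with weights $k$ and ages $f\in[0,1)$.

Put $\ell=\lambda+\rho$. On $IA$ we have $\mathsf S=(\ell-fz)e^{-z\partial_\lambda}$. On all other fixed components, $\mathsf S$ has one factor of $w$.

**Proposition 5.** There is an operator $x$ of degree one on $M$ with $L_Wx=\mathsf SL_W$. The sequence
$$0\to M\xrightarrow{\,x\,}M\xrightarrow{\operatorname{res}}H_V[z]\otimes\mathbb F[w^\pm][[Q,\theta]]\to0$$
is exact. Moreover $x\lambda=(\lambda-z)x$, and $x$ commutes with all the operators $\nabla$.

*Proof.* We follow [I1, §3]. Let $\widehat W\to\mathbb P^1$ be the $W$-bundle associated with $\mathcal O(-1)$, and let $z$ be the parameter of the rotation of $\mathbb P^1$. Define $x$ by the genus-zero invariants of $\widehat W$ of degree one over $\mathbb P^1$. The input lies over $0$, the output over $\infty$, and the bulk class is lifted to $\widehat W$. Classes are weighted as before, with an extra factor $w$.

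The space $\widehat W$ maps properly to the total space of $\mathcal O(-1)$, which has only the zero section. So the moduli spaces are proper and evaluate into the central fibre. Thus $x$ is defined without localization, and $\operatorname{res}\circ x=0$. For fixed $d$ the exponent of $w$ is bounded below, so by homogeneity $x$ acts on $M$.

A fixed stable map consists of fixed maps to the two fibres, joined by the constant section through a point of some $F$. The only orbifold feature is that this section may be twisted by inverse elements at $0$ and $\infty$. Since $T$ acts trivially on $F$, such sections are parametrized by $IF$.

As in [I1, Theorem 3.14], the sums over the two fibres give $L_W$ and its adjoint. By unitarity, $L_WxL_W^{-1}$ is the contribution of the section. A normal line of weight $k$ and age $f$ has degree $-k$ on the section. It contributes the Euler class of its invariant part at $\infty$ divided by $e(H^0-H^1)$, which is $[\nu+k\lambda-fz]_k$. This gives $\mathsf S$.

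The bundle associated with $\mathcal O(1)$ gives $\mathsf S^{-1}$ in the same way. A section of $\mathcal O(1)$ is determined by its values at $0$ and $\infty$. So the output evaluation is proper on the locus where the input lies in the central fibre. Hence $x^{-1}$ maps $\ker(\operatorname{res})$ into $M$, which proves exactness. The commutation relations are immediate for $\mathsf S$. ∎

We may therefore view $M$ as a module with connection in the variables $(x,w,s,Q,\theta)$, with $\lambda$ acting as $\nabla_{x\partial_x}$.

### The Fourier transform

Let $x$ also denote a variable, and put $\hat\lambda=x+zx\partial_x-\rho$. This operator is invertible on $H_A[x^\pm][[z]]$. For $\gamma$ in a sector of $A$ of normal age $f$, and for $c\in\mathbb C[\lambda^{\pm1}]((z))$, define
$$\mathsf F\big(c(\lambda,z)\gamma\big)=c(\hat\lambda,z)\,x^f\gamma .$$
We have $\hat\lambda x=x(\hat\lambda+z)$ and $(\hat\lambda+\rho-fz)x^f=x^{f+1}$. Therefore
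$$\mathsf F\lambda=\hat\lambda\mathsf F,\qquad\mathsf F\mathsf S=x\mathsf F,\qquad\mathsf F\big([\ell-fz]_j\gamma\big)=x^{f+j}\gamma\quad(j\in\mathbb Z).\tag{4.1}$$
Rational functions are expanded at $z=0$ before $\mathsf F$ is applied. From now on $q=w/x$.

**Proposition 6.** There are a series $\tau\in H_A\otimes\mathbb F[q^\pm,x^\pm][[Q,\theta]]$ and a map $\Phi:M\to H_A[z]\otimes\mathbb F[q^\pm,x^\pm][[Q,\theta]]$ such that
$$\mathsf F(L_W\alpha|_{IA})=L_A(\tau)\Phi(\alpha).$$
The vector $\tau_0=\tau|_0$ depends only on $q$, involves only positive powers of $q$, and is admissible.

*Proof.* We first work formally. Let $\mathfrak n$ be the ideal generated by the nonzero effective classes of $W$, by $\theta$, and by the $s_v$ if $V=X$.

*Step 1: localization.* On a fixed locus contributing to $L_W\alpha|_{IA}$, there are two possibilities for the last marking. Either it lies on a maximal subcurve mapped into $A$, or it lies at the end of a cover of a one-dimensional orbit, of $A$-degree $k>0$. In the second case $k\equiv-f \pmod{\mathbb Z}$ and $\psi=-\ell/k$.

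Let $\mathbf t(z)$ be the restricted bulk class plus the contributions of the second kind to $zL_W1$, expanded at $z=0$. The contributions of the first kind are the invariants of $A$, twisted by the inverse Euler class of its normal bundle, with $\mathbf t(-\psi)$ inserted at the other special points. So $zL_W1|_{IA}$ lies on the twisted cone. This is the usual argument of Givental and Brown; see [CCIT2] for stacks. Differentiating in $\theta$ and using $\lambda$-linearity shows that every $L_W\alpha|_{IA}$ lies in the tangent space there.

*Step 2: transforming the tangent space.* Let $zJ(t)$ be the ordinary $J$-function of $A$ at the point $\sum t^ix^{f_i}\phi_i$, with Novikov variable $q=w/x$. By (R1), its terms in a sector of age $f$ have the form $x^{f+j}\gamma$ with $j\in\mathbb Z$. Replace each by $[\ell-fz]_j\gamma$, and call the result $I(t)$. Then $\mathsf FI=J$.

The series $zI(t)$ is the hypergeometric modification of [CCIT1, Theorem 4.6], and that theorem says that it lies on the twisted cone. Modulo $\mathfrak n$, we have $I=1+t/z+O(t^2)$. So the tangent space of Step 1 is spanned by the vectors $z\partial_iI(p(\lambda))$, for some $p(\lambda)\in\mathfrak nH_A[\lambda^{\pm1}]$.

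Put $J_u=\mathsf FI(t+up(\lambda))$. It solves
$$z\partial_uJ_u=\mathsf PJ_u,\qquad\mathsf P=\sum_i p^i(\hat\lambda)\,z\partial_i .$$
For any $\tau(x,t,u)$, the quantum differential equations show that $z\partial_i$ and $\hat\lambda$ preserve the lattice of $L_A(\tau)$. The operator $\hat\lambda$ is invertible on that lattice, because its leading term is $x-\rho$.

Try $J_u=L_A(\tau)y$ with $y$ regular. The equation becomes
$$(\partial_u\tau)\star y+z\partial_uy=L_A^{-1}\mathsf PL_A\,y,$$
and the right side is regular. Initially $y=1$. So the equation determines $\partial_u\tau$ at $z=0$, and then $\partial_uy$. Since $\mathsf P\equiv0$ modulo $\mathfrak n$, it can be solved by successive approximation. By uniqueness, the solution is $J_u$.

Setting $u=1$, differentiating in $t$ and putting $t=0$ shows that $\mathsf F$ maps the tangent space of Step 1 into the lattice of one matrix $L_A(\tau)$. This defines $\tau$ and $\Phi$.

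*Step 3: polynomiality.* Consider the coefficient of $Q^dw^es^\gamma\theta^I$ in $L_W\alpha|_{IA}$. Removing the orbit cover of Step 1 leaves a curve of $A$-degree at least $-C\,h\cdot d$. Hence $k\le k_0:=e+C\,h\cdot d$.

Multiply the coefficient by $\prod(\ell+kz)$, over $0<k\le k_0$ with $k\equiv-f$. The result is a Laurent polynomial in $z$ and $\lambda$. It is polynomial in $\lambda$, because its expansion in $z^{-1}$ is. By (4.1), the transform of the coefficient is a Laurent polynomial in $z$ and $x$, with $x$-exponents at least $-k_0$.

In the variables $q,x$, therefore, only monomials $Q^dq^ex^j$ with $e,j\ge-C\,h\cdot d$ occur. This condition is closed under products. So it passes to $\tau$ and $\Phi$, which are computed recursively from their defining equation. They are regular, and $q,x,z$ have positive degree. By homogeneity, only finitely many monomials in $q,x,z$ accompany each $Q^d\theta^I$.

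*Step 4: the origin.* Put $Q=\theta=0$. By (R1), (R2) and restriction to a general point, $\mathsf F(L_W1|_{IA})$ is admissible, with integer exponents $j\ge0$. The recursion gives the same for $\tau_0$.

Curves with $d=e=0$ are contracted in $\mathcal W$. Those contributing here lie in $A$, and its normal bundle is trivial on them by (R2). So the part with $e=0$ is $L_A(0)1$, and $\tau_0$ has no term with $e=0$. Since $\deg\tau_0=1$, the terms with $e>0$ have $j=0$. ∎

## 5. Recovering $V$ from $A$

Substitute $\tau=\tau_0+t'$ in the quantum connection of $A$. The homogeneity argument of Step 3 shows that this gives a connection on
$$\mathcal E_A=H_A\otimes\mathbb F[q^\pm][[z,Q,t']].$$
Let $\mathfrak m$ denote the ideal generated by $z$, $Q$ and the bulk variables. Modulo $\mathfrak m$, the operator $\nabla_{q\partial_q}$ is the matrix $\kappa=(q\partial_q\tau_0+\rho)\star$.

**Theorem 7.** There are $\varphi\in H_V\otimes\mathbb F[q^\pm][[Q,t']]$ and a regular flat map $\Psi:\mathcal E_A\to\varphi^*\mathrm{QDM}(V)$ such that:

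- (a) $\varphi$ is a submersion in $t'$, and $\varphi|_0$ is a sum of negative powers of $q$ times classes of degree greater than one.
- (b) Modulo $\mathfrak m$, $\Psi$ maps the generalized kernel of $\kappa$ isomorphically onto $H_V\otimes\mathbb F[q^\pm]$. Also $\Psi|_0$ respects the sectors of $S$.
- (c) The vectors $\delta_v\tau_0$, for $v$ new, are linearly independent over $\mathbb F$.

The pullback by $\varphi$ makes sense. By homogeneity, $L_V$ and the quantum product are coefficientwise polynomial in the coordinates of negative degree.

*Proof.* Let $\mathbb L$ be the graded field of homogeneous Laurent series in $x^{1/m}$ over $\mathbb F[w^\pm]$. By (4.1), $\Phi$ is $x$-linear. It is flat for the pullback of $\mathcal E_A$ by $t'=\tau-\tau_0$, twisted by $e^{x/z}$.

*Step 1: $\Phi$ becomes an isomorphism over $\mathbb L$.* Modulo $\mathfrak n$, the vector $\Phi(i_*\gamma)$ is $x\gamma$ if $f=0$, and $x^f\gamma$ otherwise. So the determinant of these vectors is nonzero modulo $\mathfrak m$. Hence $\Phi$ is onto after reducing modulo $\mathfrak m$ and tensoring with $\mathbb L$.

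On $M_0=M/\mathfrak mM$, the operator $x$ is a $\lambda$-linear matrix $\mathsf x(\lambda)$. Put $\chi(x,\lambda)=\det(x-\mathsf x(\lambda))$. Then $M_0\otimes_{\mathbb F[w^\pm][x]}\mathbb L$ has dimension $\deg_\lambda\chi$. The characteristic polynomial of $\lambda$ on it is proportional to $\chi$.

At $Q=\theta=0$, the matrices $L_W^{\pm1}$ are power series in $w$, and $\mathsf S$ is divisible by $w$ away from $IA$. So $\operatorname{tr}\wedge^j\mathsf x$ is divisible by $w^{\max(0,\,j-\dim H_A)}$. It is homogeneous of degree $j$, and $\deg w=n$. Its $\lambda$-degree is therefore at most $\dim H_A$.

Thus $\deg_\lambda\chi\le\dim H_A$, and our surjection is bijective. Passing to the graded pieces of the $\mathfrak m$-filtration, $\Phi$ is an isomorphism on the completion of $M\otimes\mathbb L$.

For $\alpha\in\Theta$ we have $\Phi(\alpha)\equiv\partial_\alpha\tau\star\Phi(1)$ modulo $z$. So $\theta\mapsto\tau$ is a submersion over $\mathbb L$.

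*Step 2: the zero eigenvalue.* By Proposition 5, the cokernel of $\mathsf x$ has dimension $\dim H_V$. So $\chi(0,\lambda)$ is nonzero of that degree. Hence exactly $\dim H_V$ roots $\lambda$ of $\chi$ stay bounded as $x\to0$ with $w$ fixed.

On the other hand, $\Phi$ identifies $\lambda$ with $x-\kappa$ modulo $\mathfrak m$. By homogeneity, the eigenvalues of $\kappa$ are $c\,(w/x)^{1/(n-1)}$ with $c\in\mathbb F$. Such an eigenvalue is bounded only if $c=0$. So the generalized kernel of $\kappa$ has dimension $\dim H_V$, and it is exactly the part on which $\lambda$ has bounded eigenvalues.

*Step 3: a map to $V$.* Since $\operatorname{res}\lambda=0$, Proposition 5 lets us define $\partial=x^{-1}\lambda$ on $M$. It satisfies $[\partial,x]=z$. Put
$$\Lambda_M(\alpha)=\sum_{k\ge0}\frac{x^k}{k!\,z^k}L_V(\operatorname{res}\theta)\operatorname{res}(\partial^k\alpha).$$
This map is $x$-linear. It sends $\partial$ to $z\partial_x$ and $\nabla_w$ to $zw\partial_w$, and it is flat in the remaining directions.

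By Proposition 5, its image spans a lattice $\mathcal T$ over $\mathbb F[w^\pm][[x,z,Q,\theta]]$, with basis the images of lifts of a basis of $H_V$. This lattice is stable under $z\partial_x$ and $z\partial_\theta$. At $x=0$ it is the lattice of $L_V(\operatorname{res}\theta)$.

We claim that $\mathcal T$ is the lattice of $L_V(\tilde\varphi)$ for some $\tilde\varphi=\operatorname{res}\theta+O(x)$. This is the unfolding argument of Barannikov and Hertling–Manin. Suppose the claim holds modulo $x^k$. Modulo $x^{k+1}$, write $\mathcal T$ as the lattice of $L_V(\tilde\varphi)(1+x^k\mathsf N)$, with $\mathsf N=O(z^{-1})$.

Stability under $z\partial_x$ gives $\mathsf N=\mathsf N_1/z$. Since $\operatorname{res}$ maps $\Theta$ onto $H_V$, stability under $z\partial_\theta$ shows that $\mathsf N_1$ commutes with every quantum multiplication. So $\mathsf N_1=(\mathsf N_11)\star$. Adding $x^k\mathsf N_11$ to $\tilde\varphi$ removes it and proves the claim.

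Put $\Psi=L_V(\tilde\varphi)^{-1}\Lambda_M\Phi^{-1}$. It is a regular flat surjection over $\mathbb L$. On its target, $\lambda$ acts modulo $\mathfrak m$ by $(x\partial_x\tilde\varphi)\star$, which is bounded as $x\to0$. Step 2 now gives the first assertion of (b). At the origin, $L_W$, $\mathsf S$, $\mathsf F$, $L_A(\tau_0)$ and $\Lambda_M$ respect the sectors of $S$. So does $L_V(\tilde\varphi)$, by uniqueness of Birkhoff factorization. This gives the second assertion.

*Step 4: eliminating $x$.* By Step 1, we may take coordinates $(x,q,Q,t',\theta'')$. Let $\zeta$ be $x\partial_x$ or one of the $\partial_{\theta''}$ in these coordinates, and put $\varphi=\tilde\varphi-x1$. Flatness reads
$$z\,\zeta\Psi+(\zeta\varphi)\star\Psi=0.$$
Put $z=0$. Surjectivity gives $\zeta\varphi=0$, and then $\zeta\Psi=0$. So $\varphi$ and $\Psi$ depend only on $(q,Q,t')$.

The map $\varphi$ is a submersion because $\operatorname{res}$ is. The series $\varphi|_0$ is $O(x)$ for fixed $w$ and depends only on $w/x$. So it involves only negative powers of $q$, and homogeneity gives (a).

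Finally, suppose that $\delta=\sum_{v\text{ new}}c_v\delta_v$ kills $\tau_0$. Then $\nabla_\delta$ vanishes on $\mathcal E_A/\mathfrak m$. By surjectivity, $\sum c_ve_v+\delta\varphi|_0=0$. The component in cohomological degree one is $\sum c_ve_v$, so all $c_v$ vanish. This proves (c). ∎

## 6. Proof of Theorem 3

Assume the theorem for $S'$, and denote its data by primes.

**Step 1: the new parameters.** Let $\mathcal P$ be the space of admissible vectors $\sum_{e>0}q^ep_e$ of degree one, with $p_e\in H'$. We claim that $\dim\mathcal P$ is the number of new indices.

By (2.1), we may count in $H_{X'}$. The class $p_e$ has degree $1-(n-1)e\in(0,1)$. So it is a combination of fundamental classes of twisted sectors given by elements $\gamma$ of the local groups $G$. Off $E$ these have age at least one, so the sectors lie in $E$.

Let $e^{2\pi if_j}$, with $0\le f_j<1$, be the eigenvalues of $\gamma$ on $N$. Suppose the sector is the projectivized eigenspace with exponent $f$. Then $\mathcal O(E)$ has age $f$ on it, and the sector has age
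$$f+\sum_j\langle f_j-f\rangle=\operatorname{age}(\gamma)-(n-1)f+\#\{j:f_j<f\}.$$
Admissibility requires $e=f+k$ for an integer $k\ge0$. The degree condition becomes
$$\operatorname{age}(\gamma)+\#\{j:f_j<f\}+(n-1)k=1.$$
Hence $\operatorname{age}(\gamma)=1$, $k=0$ and $f=\min f_j>0$. There is exactly one such sector for each new index. This proves the claim.

Write $t_a$ for the general element of $\mathcal P$, and adjoin its linear coordinates to $K'$. This gives $K=\mathbb C(a_1,\dots,a_r)$.

For a model $V$, put $t_V=\mu'^{-1}(\tau_0)|_{Q=0}$. At $Q=0$, the matrix $\Pi'(t_V)$ is the normalized factor of $g'^{-1}L_A(\tau_0)$. Both factors are therefore admissible, and so is $t_V$. Thus $t_V$ is a point of $\mathcal P\otimes\mathbb F_V$.

The new $\delta_v$ kill $K'$ and the coefficients of $\mu'$. By Theorem 7(c) and induction, the Jacobian $(\delta_va_i)$ is block triangular and invertible. So $t_V$ defines an embedding $K\subset\mathbb F_V$.

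**Step 2: the summand.** By (2.1), the connection matrices in the frame $\Pi'$ are regular. Substituting $t=t_a+t'$ gives a connection on
$$\mathcal E=H'\otimes O[q^\pm][[z,Q,t']].$$
Here $O\subset K$ is a finitely generated algebra, which we will enlarge finitely many times. The same substitution is allowed in $R'^{\pm1}$ and $\mu'^{\pm1}$, again by homogeneity. It identifies $\mathcal E\otimes\mathbb F_V$ with $\mathcal E_A$ for every model $V$.

After enlarging $O$, the module $\mathcal E/\mathfrak m$ is a direct sum of two free modules, on which $\kappa$ is respectively nilpotent and invertible. The operator $\nabla=\nabla_{q\partial_q}$ acts by $\kappa$ on each graded piece of the $\mathfrak m$-filtration. Fitting decomposition on the finite quotients therefore gives $\mathcal E=\mathcal E^0\oplus\mathcal E^1$, with $\nabla$ topologically nilpotent on $\mathcal E^0$ and bijective on $\mathcal E^1$.

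Both summands are submodules, by the Leibniz rule and the topological nilpotence of $zq\partial_q$ on scalars. They are preserved by the other connection operators, which commute with $\nabla$. At the origin they are graded by the sectors of $S$.

By Theorem 7(b), $\Psi$ restricts to an isomorphism $\mathcal E^0\otimes\mathbb F_V\cong\varphi^*\mathrm{QDM}(V)$. Put $\Lambda_V=L_V(\varphi)\Psi$ on this summand.

**Step 3: its solutions.** Let $\mathcal H$ be the graded $K[z^{\pm1}]$-module of elements of $(\mathcal E^0\otimes K)|_0[z^{-1}]$ killed by $\nabla$. Over $\mathbb F_V$, the map $\Lambda_V|_0$ provides a full set of solutions. Applying $K$-linear functionals $\mathbb F_V\to K$ coefficientwise gives solutions over $K$, and these span. So $\Lambda_V|_0$ restricts to an isomorphism
$$g:\mathcal H\otimes\mathbb F_V\to H_V\otimes\mathbb F_V[z^{\pm1}].$$
The module $\mathcal H$ inherits the sector grading, the connection along $K$, and the residues $D=\nabla_D|_0$. The map $g$ respects all three.

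A matrix of solutions is of finite type. To see this, make a gauge transformation by a high truncation of it. The equation becomes $q\partial_qy=\mathsf By$, with $\mathsf B=O(z)$ of finite type and $y=1+O(z)$. By homogeneity, for large $k$ the operator $q\partial_q$ multiplies the entries of the $z^k$-coefficient of $y$ by nonzero rational numbers. So the recursion introduces no further denominators.

The map $\Lambda=g^{-1}\Lambda_V$ is tautological at the origin. Its other coefficients are determined recursively by flatness in $t'$ and $Q$. This recursion inverts only $z$, integers, and the operators $z(h\cdot d)+\operatorname{ad}h$, where $h$ is nilpotent. So $\Lambda$ is defined over $K$, is of finite type, and is independent of $V$. Put $\mathcal T=\Lambda(\mathcal E^0)$. Then $g\mathcal T$ is the lattice of $L_V(\varphi)$.

**Step 4: eliminating $q$.** The lattice $\mathcal T|_0$ lies between two multiples $z^{\pm k}$ of a constant lattice. It is thus a $K[q^\pm]$-point of a Grassmannian, and has a limit $\mathcal T_\infty\subset\mathcal H$ as $q\to\infty$. By Theorem 7(a), $g\mathcal T_\infty$ is the lattice of $L_V(0)|_{Q=0}$.

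The kernel of $h^{\dim S}$ on $H_V$ is $H_V^{>0}$. So we can choose a basis of $\mathcal T_\infty$, homogeneous for degree and sector, consisting of a vector $1$ of degree zero and vectors of positive degree in $\ker h^{\dim S}$. Let $H$ be its complex span. Then $\mathcal H=H\otimes K[z^{\pm1}]$, and $g$ respects $H^{>0}$.

At the origin, the lattice of $g^{-1}L_V(\tau)$ is $H[z]$. So this matrix has a normalized factor $\Pi_V$. Define $t$ by $\Pi_V1=1+t/z+O(z^{-2})$. At the origin, the derivative in the direction $\alpha$ of the $z^{-1}$-coefficient of $\Pi_V$ is conjugate to $\alpha\star$, by a fixed graded matrix. That matrix preserves the line of $1$, so $\tau\mapsto t$ is invertible. Let $\mu$ be its inverse. Then (2.1) holds with $\Pi_V$ in place of $\Pi$.

It remains to show that $\Pi_V$, as a series in $t$, is defined over $K$, is of finite type, and is independent of $V$.

By homogeneity, $\Pi_V^{\pm1}$ and $\mu^{\pm1}$ are coefficientwise polynomial in the variables of negative degree. In $R^{\pm1}$, high powers of these variables come with high powers of $z$. We may therefore substitute $\tau=\varphi$ in (2.1). This shows that the normalized basis of $\mathcal T$ is $\Pi_V(\mathbf t)$, where $\mathbf t=\mu^{-1}(\varphi)$.

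But $\mathcal T$ does not depend on $V$. By uniqueness of Birkhoff factorization, both $\Pi_V(\mathbf t)$ and $\mathbf t$ are defined over some $O[q^\pm]$ and are independent of $V$.

The map $\mathbf t$ is a submersion in $t'$. Composing with a formal section, we find that $\Pi_V(\mathbf t|_0+t'')$ has the same two properties. The vector $\mathbf t|_0$ lies in the directions of negative degree, in which $\Pi_V$ is polynomial. Translating back by $-\mathbf t|_0$ completes the proof. ∎

## 7. Convergence

Call an element of $\mathbb F$ *small* if it has positive valuation. A *coordinate system* is a tuple $b_v=s_v(1+\text{small})$. Every element of $\mathbb F$ can be re-expanded in $b$. Let $\mathbb F_b^c$ be the set of elements
$$b^{\gamma_0}f(b^{\gamma_1},\dots,b^{\gamma_k}),$$
where $f$ is a convergent power series and $b^{\gamma_1},\dots,b^{\gamma_k}$ are small.

Monomial ideals are finitely generated, so a nonzero element can be written in this form with $f(0)\ne0$. Hence $\mathbb F_b^c$ is a field. It is henselian by the implicit function theorem. Its residue field is $\mathbb C$ and its value group is divisible, so it is algebraically closed.

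**Lemma 8.** In Theorem 3, the field $K$ and the coefficients of $g$ lie in $\mathbb F_s^c$.

*Proof.* Let $\bar K$ be the algebraic closure of $K$ in $\mathbb F$. Its leading exponents form a subspace $\Gamma_0\subset\mathbb Q^r$. Choose a coordinate system with $b^\gamma\in\bar K$ for all $\gamma\in\Gamma_0$.

Suppose an element of $K$ involved a monomial $b^\gamma$ with $\gamma\notin\Gamma_0$. Take the first such monomial and subtract the finitely many earlier terms. The result lies in $\bar K$ and has leading exponent $\gamma$, a contradiction. The condition $\det(\delta_va_i)\ne0$ now forces $\Gamma_0=\mathbb Q^r$. So $K$ is algebraic over $\mathbb C(b)$, and $K\subset\mathbb F_b^c$.

By homogeneity we may put $z=1$. Define the derivation $\partial b^\gamma=\operatorname{val}(b^\gamma)b^\gamma$, and put
$$\mathsf E=\sum\operatorname{val}(b_v)E_v,\qquad\tilde g=\exp\Big(\sum\log(s_v/b_v)E_v\Big)g .$$
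Flatness of $g$ gives $\partial\tilde g+\mathsf E\tilde g=\tilde g\,\Gamma$, for a matrix $\Gamma$ over $\mathbb F_b^c$.

Let $g_1$ be a truncation of $\tilde g$ such that $y=\tilde gg_1^{-1}=1+\text{small}$. Then
$$\partial y+[\mathsf E,y]=y\,\mathsf B,$$
where $\mathsf B$ is small and has entries in $\mathbb F_b^c$. Write $\mathsf B$ as a convergent series in finitely many small monomials. The equation determines $y$ recursively as a series in the same monomials. Since $\mathsf E$ is nilpotent, the operators $(\operatorname{val}(b^\gamma)+\operatorname{ad}\mathsf E)^{-1}$ that occur are uniformly bounded. So $y$ is majorized by a geometric series in a majorant of $\mathsf B$. Hence $\tilde g$ has entries in $\mathbb F_b^c$.

By (2.1), $g(1)$ is a multiple of $L_V(0)1|_{Q=0}$. Divide the degree-one component of $\tilde g(1)$ by its degree-zero component. The result is $\sum s_v\mathbf 1_v$ for $X$, and $\sum\log(s_v/b_v)E_v$ for $Y$. In both cases $s_v\in\mathbb F_b^c$. The inverse function theorem then gives $\mathbb F_b^c=\mathbb F_s^c$. ∎

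## 8. Proofs of Theorem 1 and Corollary 2

Now $S$ is the coarse space of $X$.

**Part (1).** By (2.1), $L_V(\mu(t))$ is the normalized factor of $g\Pi(t)$. So all coefficients of $L_V$, $\mu^{\pm1}$ and $R^{\pm1}$ lie in one finitely generated subalgebra of $\mathbb F_s^c$. For a single large $\varrho$, they all converge absolutely near the torus $|s_v|=e^{-\varrho\operatorname{val}(s_v)}$.

For $X$ the coefficients of $L_X$ are power series, so they converge on a polydisc. For $Y$ put $\sigma=\sum(\log s_v)E_v$. If $\omega'$ is relatively ample, then $\omega'\cdot\beta$ is bounded below on effective classes with $\pi_*\beta=d$. So convergence at $-\operatorname{Re}\sigma=\varrho\omega$ implies convergence at $\varrho\omega+\omega'$.

**Part (2).** Choose $B\subset\mathbb C^r$ so that $\Pi$, the operators $D$ and the connection on $\mathcal H$ are defined over $\mathcal O(B)$. Take the lattice spanned by $\Pi$. By (2.1), the induced connection has a simple pole along $z=0$. For each model, $s\mapsto a(s)$ is holomorphic with nonzero Jacobian. Near a general point it is therefore a chart of $B$, and there (2.1) is the required isomorphism.

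**Part (3).** The maps $g_X$ and $e^{\sigma/z}g_Y$ are flat trivializations of $\mathcal H$ on these two charts. Since $B$ is connected, we can join the charts by a path. Let $\mathbb U$ be parallel transport along it, written in these trivializations. It preserves degree and commutes with $H^2(S)$. The lattice spanned by $\Pi$ is the required holomorphic family.

We must show that a scalar multiple of $\mathbb U$ preserves the pairing $(\alpha,\beta)=\int\alpha(-z)\cup\operatorname{inv}^*\beta(z)$. Define an operator $\mathsf C$ of degree zero by
$$(\mathbb U^{-1}\alpha,\mathbb U^{-1}\beta)_X=(\alpha,\mathsf C\beta)_Y .$$
By unitarity of $\mathbf L_X$, the pairing of $X$ is regular on the lattices over the first chart. By analytic continuation it is regular on the whole family. The lattice of $\mathbf L_Y$ is self-dual, so $\mathbf L_Y^{-1}\mathsf C\mathbf L_Y$ is regular.

This expression is a polynomial in $\sigma$ whose coefficients are convergent series in $e^\sigma$. Its polar part therefore vanishes term by term. The term of curve class zero shows that
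$$e^{-\tau/z}\,\mathsf C\,e^{\tau/z}\ \text{ is regular for all }\tau\in H_Y.\tag{8.1}$$

Let $\mathfrak c$ be the finite-dimensional space of degree-zero operators satisfying (8.1), and let $\omega_Y$ be an ample class on $Y$. The nilpotent operator $\operatorname{ad}(\omega_Y/z)$ preserves $\mathfrak c$.

Suppose $\sum_{k\ge0}z^k\mathsf C_k$ lies in its kernel. Then $\mathsf C_k$ has degree $-k$ and commutes with $\omega_Y$. By hard Lefschetz, $\mathsf C_k=0$ for $k>0$. By (8.1), $\mathsf C_0$ commutes with all cup products, so it is a scalar.

The kernel thus consists of the scalars. If $\mathfrak c$ were larger, some commutator $[\omega_Y/z,\mathsf C']$ would be a nonzero scalar. This is impossible, since its trace is zero. Hence $\mathsf C$ is a scalar, and after rescaling $\mathbb U$ is symplectic.

By degree, $\mathbb U(1)=\epsilon+O(z^{-1})$ for a constant $\epsilon$. Comparing $(1,h^{\dim S})$ on the two sides gives $\epsilon^2=1$. We choose the sign of $\mathbb U$ so that $\epsilon=1$. ∎

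**Proof of Corollary 2.** The argument follows [CIT]. The hypothesis makes $h$ a Lefschetz operator on $H_X$, centred in degree $\frac12\dim S$. The spaces $H_X$ and $H_Y$ have the same graded dimensions, namely those of $H$. The operator $h$ has the same Jordan type on both, because $\mathbb U$ commutes with it.

For a given Jordan type, the sum of $(\deg-\frac12\dim S)^2$ over a homogeneous basis is minimal exactly when all Jordan strings are centred. So $h$ is a Lefschetz operator on $H_Y$ too.

The $z^k$-coefficient of $\mathbb U$ has degree $-k$ and commutes with $h$. It therefore vanishes for $k>0$, and the same holds for $\mathbb U^{-1}$. Thus $\mathbb U=U_0+U_1z^{-1}+\cdots$, where $U_0$ is a graded isometry with $U_01=1$.

Off a proper analytic subset of the universal cover of $B$, our family has a Birkhoff factorization, and the continued $s_v$ are local coordinates. The complement of this subset is connected. So $\mathbf L_X$ continues analytically in $s$ to the chart of $Y$. There, uniqueness of the factorization gives
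$$\mathbf L_Y=\mathbb U\,\mathbf L_X\,U_0^{-1}.$$
Applying this to $1$ shows that the full bulk parameters are related by $\tau_Y=U_0\tau_X+c$, with $c=U_11$. At the origin, this affine map sends an open subset of $\bigoplus\mathbb C\mathbf 1_v$ into $\bigoplus\mathbb CE_v$, so $c\in\bigoplus\mathbb CE_v$. Differentiating the displayed identity identifies the quantum products. ∎

## References

- [ADE] *Equivariant cohomological crepant resolution conjecture for ADE-orbifolds*, arXiv:2609.17494.
- [BCR] A. Brini, R. Cavalieri, D. Ross, *Crepant resolutions and open strings*, arXiv:1309.4438.
- [BG] J. Bryan, T. Graber, *The crepant resolution conjecture*, arXiv:math/0610129.
- [BM] A. Brini, J. Ma, *Integral and higher-genus quantum McKay correspondence in type D*, arXiv:2610.22359.
- [CCIT1] T. Coates, A. Corti, H. Iritani, H.-H. Tseng, *Computing genus-zero twisted Gromov–Witten invariants*, Duke Math. J. 147 (2009); numbering as in arXiv:math/0702234.
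- [CCIT2] T. Coates, A. Corti, H. Iritani, H.-H. Tseng, *A mirror theorem for toric stacks*, arXiv:1310.4163.
- [CIJ] T. Coates, H. Iritani, Y. Jiang, *The crepant transformation conjecture for toric complete intersections*, arXiv:1410.0024.
- [CIT] T. Coates, H. Iritani, H.-H. Tseng, *Wall-crossings in toric Gromov–Witten theory I*, Geom. Topol. 13 (2009).
- [CR] T. Coates, Y. Ruan, *Quantum cohomology and crepant resolutions: a conjecture*, arXiv:0710.5901.
- [GYY] Z. Gu, S. Yu, T. Y. Yu, *Quantum cohomology of variations of GIT quotients and flips*, arXiv:2508.15770.
- [HC] *On the Hilbert–Chow crepant resolution conjecture*, arXiv:2601.03036.
- [Hu] X. Hu, *The quantum McKay correspondence for singularities of type D*, Adv. Math. (2013).
- [HYZZ] T. Hinault, T. Y. Yu, C. Zhang, S. Zhang, *Decomposition and framing of F-bundles and applications to quantum cohomology*, arXiv:2411.02266.
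- [I1] H. Iritani, *Shift operators and toric mirror theorem*, arXiv:1411.6840.
- [I2] H. Iritani, *Quantum cohomology of blowups*, arXiv:2307.13555.
- [IR] Y. Ito, M. Reid, *The McKay correspondence for finite subgroups of SL(3,C)*, in Higher-dimensional complex varieties, de Gruyter, 1996.
- [LQ] W.-P. Li, Z. Qin, *The cohomological crepant resolution conjecture for the Hilbert–Chow morphisms*, arXiv:1201.3094.
- [PT] R. Pandharipande, H.-H. Tseng, *Higher genus Gromov–Witten theory of Hilb$^n(\mathbb C^2)$ and CohFTs associated to local curves*, Forum Math. Pi 7 (2019).
- [Wi] J. Wise, *The genus zero Gromov–Witten invariants of $[\mathrm{Sym}^2\mathbb P^2]$*, arXiv:math/0702219.
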